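# The Limits of Local Optimization in Disordered Spin Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local solver predicts a ground-state bond of a spin glass from the couplings of a subsystem. Numerical work by Shen *et al.* suggested that, in the Sherrington–Kirkpatrick model, its error is governed by the fraction of spins retained. We prove that the threshold is set instead by the *number* $k$ of spins omitted. If $k\to\infty$, however slowly compared with the system size $N$, the error rate of every solver tends to $1/2$. For bounded $k$ the subsystem ground state beats a coin toss, but one omitted spin already keeps the error away from zero. The model therefore has the highest level of local hardness. It also follows that ground-state disorder chaos begins at noise strength $1/N$, and that nearly orthogonal excitations exist at bounded energy. For lattice spin glasses in any dimension $d\ge2$, we show that the bond-averaged error cannot decay faster than the inverse side of the subsystem.

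---

Many methods for large optimization problems assume that a piece of the solution can be read off from a piece of the input. This can fail because the solver uses its piece badly. It can also fail because the piece does not contain the answer, and then no amount of computation helps. Spin-glass ground states (GSs) are a natural place to tell these two failures apart.

Shen, Ortiz, Dong, Weigel, and Nussinov [1] studied the local single bond solver (LSBS), which predicts a GS product $\sigma_i\sigma_j$ by its value in the GS of a subsystem. On square and cubic lattices they fitted error rates $L_{\rm sub}^{-\kappa}$, with $\kappa\approx0.685$ and $0.18$ respectively. For all-to-all couplings their data collapsed as a function of $N_{\rm sub}/N$. They proposed four levels of local hardness:

- **I.** A subsystem of bounded size makes no errors.
- **II.** Any error tolerance is met by a subsystem whose size does not depend on $N$.
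- **III.** Any tolerance is met by some proper subsystem, which may grow with $N$.
- **IV.** No proper subsystem gets below some fixed positive error rate.

On numerical grounds they placed the lattices at level II and the all-to-all model at level III or higher.

Here, we settle the all-to-all case and locate its threshold. The Hamiltonian is

$$H=-\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j,\qquad \sigma_i=\pm1. \tag{1}$$

In the Edwards–Anderson (EA) model [2], the $J_{ij}$ are independent standard Gaussians on nearest-neighbor bonds. In the Sherrington–Kirkpatrick (SK) model [3], all pairs interact and $J_{ij}=g_{ij}/\sqrt N$, with independent standard Gaussians $g_{ij}$. The GS $\sigma$ is almost surely unique up to a global flip. A *solver* is any rule, possibly randomized, that returns $\pm1$ from the couplings inside a subsystem. Its error rate $\mathcal E$ is the probability that the output differs from $\sigma_i\sigma_j$. We place no limit on its running time.

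Earlier work treats such sensitivity under the names of disorder chaos [4] and chaotic size dependence [5]. Cavity and replica calculations predict that very small perturbations reorder the low-lying SK states [6,7]. Chaos was proved at positive temperature by Chatterjee [8], and for GSs at fixed noise strength $t$ by Chen, Handschy, and Lerman [9]; see also [10]. Aronow and Lopatto [11] recently placed the variance of the GS energy between $cN^{4/15}$ and $CN^{7/15}$. Through the variance identity of [8], their upper bound gives GS chaos for $t\gg N^{-8/15}$, the best range known to us. Their lower bound shows that this route cannot reach $1/N$. They have also identified the overlap structure at positive temperature [12]. Chatterjee and Ray [13] proved a tightness property of the optimizers of slightly perturbed instances.

For the SK model, symmetry lets us take the bond to be $(1,2)$ and the subsystem to be the first $N_{\rm sub}=N-k$ spins. Throughout, $c$ and $C$ denote positive absolute constants.

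**Theorem 1.** *In the SK model:*

*(a) There is a function $\omega(k)$, tending to $0$ as $k\to\infty$, such that every solver satisfies*

$$\left|\mathcal E-\tfrac12\right|\le\omega(k)\qquad\text{for all }N\ge k+2. \tag{2}$$

*(b) There is $N_0$ such that every solver has $\mathcal E\ge c$ whenever $N\ge N_0$ and $k\ge1$.*

*(c) For each fixed $k\ge1$, the LSBS has $\limsup_{N\to\infty}\mathcal E\le\frac12-e^{-Ck}$.*

Thus, as $N\to\infty$, the errors of the LSBS and of the best possible solver tend to $1/2$ *if and only if* $N-N_{\rm sub}\to\infty$. Part (b) places the model at level IV. Part (a) shows that the collapse seen in [1] is a finite-size effect, since the limiting error is $1/2$ at every fixed ratio $N_{\rm sub}/N<1$. Even a subsystem of $N-\log\log N$ spins is asymptotically useless.

Selecting apparently stable bonds, as the contraction solver of [1] does, gives no escape. If a test based on the subsystem accepts the bond with probability $a$, the error rate among accepted bonds is at least $\frac12-\omega(k)/\sqrt a$ (End Matter).

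We next describe the mechanism. The best prediction is the sign of

$$M_{ij}=\mathbb E\left[\sigma_i\sigma_j\mid\text{couplings in the subsystem}\right]. \tag{3}$$

Suppose that $M$ stays of order one after many spins have been hidden. Then at some stage, hiding one more spin barely changes it. We show that this forces the leading eigenvectors of $M$ to obey a replica-symmetric cavity equation, which fixes their energy. A Gaussian comparison shows that this energy is attainable only if each spin responds *linearly* to its Gaussian cavity field. A bounded spin cannot do so. The proof is in the Supplemental Material (SM), and it uses neither the Parisi formula nor ultrametricity.

The same result fixes the scale of disorder chaos. Let $g'$ be an independent copy of $g$, and let $\sigma^t$ be the GS for $e^{-t}g+\sqrt{1-e^{-2t}}\,g'$. Write $R_t=\sigma\cdot\sigma^t/N$.

**Theorem 2.** *As $N\to\infty$,*

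$$\mathbb E R_t^2\to0\ \text{ if }Nt\to\infty,\qquad \mathbb E R_t^2\to1\ \text{ if }Nt\to0. \tag{4}$$

*Moreover, for each $\delta>0$ there is $\Delta<\infty$ with the following property. For all large $N$, with probability at least $1-\delta$, some configuration $\tau$ has $|\sigma\cdot\tau|\le\delta N$ and $H(\tau)-H(\sigma)\le\Delta$.*

On lattices, frustration alone limits local prediction. Let the subsystem of a bond consist of the sites within sup-norm distance $r\ge1$ of its midpoint, with $r$ an integer, and put $L_{\rm sub}=2r+1$.

**Theorem 3.** *Consider the EA model in $d\ge2$, in a box of side $L\ge4r+4$ with open or periodic boundaries. Let $\Gamma$ be the perimeter of any lattice square of side length $L_{\rm sub}$. For any choice of solvers,*

$$\frac1{|\Gamma|}\sum_{e\in\Gamma}\mathcal E_e\ge\frac1{8L_{\rm sub}}. \tag{5}$$

*With periodic boundaries the bound holds for each bond separately.*

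This excludes level I, and any power law shared by the bulk bonds must have $\kappa\le1$. Chatterjee [14] obtained a lower bound of the same order for the probability that *some* boundary condition changes a bond. Equation (5) concerns the surroundings actually drawn from the disorder, which is what an error rate requires.

In summary, the SK ground state depends on essentially all of its spins: any diverging number of them hides the value of every other bond. The proof of Theorem 1(a) applies unchanged to Gibbs samples, uniformly in the temperature. It uses compactness and gives no rate for $\omega(k)$. On lattices we have proved only a lower bound, and the decay observed in [1] remains unproved.

**References**

[1] M. Shen, G. Ortiz, Z. Dong, M. Weigel, and Z. Nussinov, arXiv:2505.02927.
[2] S. F. Edwards and P. W. Anderson, J. Phys. F **5**, 965 (1975).
[3] D. Sherrington and S. Kirkpatrick, Phys. Rev. Lett. **35**, 1792 (1975).
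[4] A. J. Bray and M. A. Moore, Phys. Rev. Lett. **58**, 57 (1987).
[5] C. M. Newman and D. L. Stein, Phys. Rev. B **46**, 973 (1992).
[6] M. Mézard, G. Parisi, and M. A. Virasoro, Europhys. Lett. **1**, 77 (1986).
[7] T. Aspelmeier, J. Phys. A **41**, 205005 (2008).
[8] S. Chatterjee, arXiv:0907.3381.
[9] W.-K. Chen, M. Handschy, and G. Lerman, Probab. Theory Relat. Fields **171**, 53 (2018).
[10] R. Eldan, J. Stat. Phys. **181**, 1266 (2020).
[11] P. M. Aronow and P. Lopatto, arXiv:2609.09103.
[12] P. M. Aronow and P. Lopatto, arXiv:2609.17442.
[13] S. Chatterjee and S. Ray, arXiv:2410.21513.
[14] S. Chatterjee, arXiv:2301.04112.
[15] G. Pisier, in Lecture Notes in Mathematics **1206**, 167 (1986).
[16] D. Slepian, Bell Syst. Tech. J. **41**, 463 (1962).
[17] F. Guerra, Commun. Math. Phys. **233**, 1 (2003).
[18] M. Stojnic, arXiv:1306.3975.
[19] F. L. Toninelli, Europhys. Lett. **60**, 764 (2002).

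## End Matter

Here we deduce Theorems 1 and 2 from the Proposition of SM Sec. S1, and we prove Theorem 3. For the SK model put $\mathcal G=-\min H$. The usual bound on a Gaussian maximum gives $\mathbb E\mathcal G\le N\sqrt{\ln2}$. Let $u(N,k)=\mathbb EM_{12}^2$ when $k$ spins are hidden. It is nonincreasing in $k$, and $u(N,0)=1$.

### Hiding many spins

A solver with output $z$ has $1-2\mathcal E=\mathbb E[zM_{12}]$. Hence Eq. (2) holds with $\omega(k)=\frac12\sup_N\sqrt{u(N,k)}$. Inserting the indicator of a test and using Cauchy–Schwarz gives the statement about accepted bonds. It remains to show that $\omega(k)\to0$.

Suppose that $u(N,k)\ge u_0>0$ along a sequence with $k\to\infty$. Put $k'=\min(k,\lfloor N/2\rfloor)$. By telescoping, some $j<k'$ satisfies

$$\eta:=u(N,j)-u(N,j+1)\le1/k'.$$

Let $n=N-j$. Let $G$ be $\sqrt{N/n}$ times the conditional expectation of $\mathcal G$ given the couplings among the first $n$ spins. Then $G$ is convex and invariant under permutations and gauge transformations. Also $\partial G/\partial g_{ij}=M_{ij}/\sqrt n$, where the matrix $M$ of Eq. (3) is positive semidefinite with unit diagonal.

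By orthogonality of conditional expectations, $\eta$ is the mean square change in $M_{12}$ when one more spin is hidden. Since $n\to\infty$ and $\eta\to0$, the Proposition gives $u(N,j)\to0$. This contradicts $u(N,j)\ge u_0$ and proves Theorem 1(a). At positive temperature, replace $\mathcal G$ by $\beta^{-1}\ln Z$.

### Hiding one spin

Choose $k_0$ with $u(N,k_0)\le\frac12$ for all $N\ge k_0+2$. Let $\mathbb E_a$ average over all couplings of spin $a$. These operators are commuting orthogonal projections, so $1-\prod_a\mathbb E_a\preceq\sum_a(1-\mathbb E_a)$. Apply this to $\sigma_1\sigma_2$, with $a$ running over $k_0$ other spins:

$$\tfrac12\le1-u(N,k_0)\le k_0\,(1-u(N,1)).$$

For every $k\ge1$ and every solver, it follows that

$$\mathcal E\ge\tfrac12\,\mathbb E(1-|M_{12}|)\ge\tfrac14(1-u(N,k))\ge\frac1{8k_0}.$$

This proves Theorem 1(b).

### Success of the LSBS for bounded $k$

Let $n=N-k$, let $\sigma^{\rm sub}$ be the subsystem GS, and let $-w$ be its energy. For each hidden spin $a$, put $z_a=n^{-1/2}\sum_{i\le n}g_{ai}\sigma_i^{\rm sub}$. The $z_a$ are independent standard Gaussians. They are independent of the remaining data: the subsystem couplings, the components of the $(g_{ai})_{i\le n}$ orthogonal to $\sigma^{\rm sub}$, and the couplings among hidden spins.

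Regard $\mathcal G$ as a convex function of $z$. Let $R=n^{-1}\sum_{i\le n}\sigma_i\sigma_i^{\rm sub}$, and let $b=\sum|J_{aa'}|$, summed over hidden pairs. Then

$$w+\sqrt{n/N}\,\|z\|_1-b\le\mathcal G(z)\le\mathcal G(0)+\sqrt{n/N}\,|R|\,\|z\|_1.$$

The left inequality tests the configuration $(\sigma^{\rm sub},\operatorname{sign}z)$. The right one evaluates the true GS at $z=0$. Therefore

$$\sqrt{n/N}\,(1-|R|)\,\|z\|_1\le Y:=\mathcal G(0)-w+b,$$

where $Y\ge0$ is independent of $z$.

Restricting $\sigma$ to the subsystem gives $\mathcal G-w\le b+\sum_a\sum_{j\ne a}J_{aj}\sigma_a\sigma_j$. By symmetry each inner sum has mean $2\mathbb E\mathcal G/N\le2\sqrt{\ln2}$. Jensen's inequality gives $\mathbb E\mathcal G(0)\le\mathbb E\mathcal G$, and $\mathbb Eb\to0$. Thus $\mathbb EY\le2k$ for large $N$, and $Y\le4k$ with probability at least $\frac12$.

Independently, all $|z_a|\ge10$ with probability $c^k$. On both events $|R|\ge\frac12$ for large $N$, so $\mathbb ER^2\ge c^k/8$. By symmetry, the LSBS satisfies $1-2\mathcal E=(n\,\mathbb ER^2-1)/(n-1)$. This proves Theorem 1(c).

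### The scale of disorder chaos

Expand $\sigma_1\sigma_2$ in orthonormal Hermite polynomials of the $g_{ij}$. The squared coefficients $w_\alpha$ sum to one, and $u(N,k)$ is the total weight of the terms that involve no hidden spin.

Choose the $k$ hidden spins uniformly from $\{3,\dots,N\}$. A term of degree $|\alpha|\le(N-2)/(4k)$ involves at most $2|\alpha|$ spins, so it avoids the hidden ones with probability at least $\frac12$. Such terms therefore have total weight at most $2u(N,k)$. Hence

$$\mathbb ER_t^2\le\frac1N+\sum_\alpha w_\alpha e^{-t|\alpha|}\le\frac1N+8\,\omega(k)^2+e^{-t(N-2)/(4k)}. \tag{6}$$

Letting $Nt\to\infty$ and then $k\to\infty$ proves the first limit in Eq. (4).

For the second limit, apply Lemma 1 of the SM to $\mathcal G$ with $\cos\theta=e^{-t}$, so that $\theta\le\sqrt{2t}$. The two gradients are at squared distance $N(1-R_t^2)$, and $g\cdot\nabla\mathcal G=\mathcal G$. Thus $\mathbb E\sqrt{1-R_t^2}\le\sqrt{2Nt\ln2}$.

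Finally, $\mathbb E[H(\sigma^t)-H(\sigma)]=(1-e^{-t})\,\mathbb E\mathcal G\le Nt$. By Eq. (6), we can fix a constant value of $Nt$ for which $\mathbb ER_t^2\le\delta^3/2$ at all large $N$. Two uses of Markov's inequality complete Theorem 2, with $\tau=\sigma^t$ and $\Delta=2Nt/\delta$.

### Error rates on lattices

We use a localized form of the familiar change from periodic to antiperiodic boundary conditions. Put the origin at the center of the square, with its sides on the lines $x_1=\pm(r+\frac12)$ and $x_2=\pm(r+\frac12)$. Let $F$ be the set of bonds that cross the strip $\{x_2=0,\ 0<x_1<2r+1\}$.

Put $\xi_e=-1$ on $F$ and $\xi_e=1$ elsewhere, and let $\sigma'$ be the GS for $J'_e=\xi_eJ_e$. Write $\sigma_e=\sigma_i\sigma_j$ for $e=\langle ij\rangle$. The loop $\Gamma$ contains exactly one bond of $F$, so $\prod_{e\in\Gamma}\xi_e\sigma'_e\sigma_e=-1$. Consequently

$$\sum_{e\in\Gamma}\mathbb P(\sigma_e\ne\xi_e\sigma'_e)\ge1. \tag{7}$$

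Fix $e\in\Gamma$. If $e$ is on the left, top, or bottom side, its subsystem contains no bond of $F$, and we put $J''=J'$. If $e$ is on the right side, obtain $J''$ from $J'$ by a gauge transformation at the subsystem sites with $x_2>0$.

In either case $J''$ has the law of $J$, agrees with $J$ inside the subsystem, and has GS product $\xi_e\sigma'_e$ on $e$. With the same internal randomness, a solver returns the same answer for $J$ and $J''$. Hence $2\mathcal E_e\ge\mathbb P(\sigma_e\ne\xi_e\sigma'_e)$.

Since $|\Gamma|=4L_{\rm sub}$, Eq. (7) gives Eq. (5). With periodic boundaries, the optimal error is the same for all bonds by symmetry. This proves Theorem 3.

# Supplemental Material

## S1. Stability under the removal of one spin

Let $g$ be a symmetric $n\times n$ array whose entries on and above the diagonal are independent standard Gaussians. The diagonal entries are dummy variables, included so that each row $g_i$ is standard Gaussian in $\mathbb R^n$. Let $\mathbb E_i$ average over row $i$.

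Let $A$ be the off-diagonal part of $g/\sqrt n$. We use the standard bound $\mathbb E\|A\|^2\le C$. The symbols $|\cdot|$, $\|\cdot\|$, and $\|\cdot\|_F$ denote the Euclidean, operator, and Frobenius norms.

**Proposition.** *Along a sequence with $n\to\infty$, let $G$ be a convex function of $(g_{ij})_{i<j}$, invariant under relabeling the spins and under each reflection $g_i\to-g_i$. Suppose that almost everywhere $\partial G/\partial g_{ij}=M_{ij}/\sqrt n$, with $M$ positive semidefinite and $M_{ii}=1$. Then*

$$\eta:=\mathbb E(M_{12}-\mathbb E_3M_{12})^2\to0\qquad\text{implies}\qquad u:=\mathbb EM_{12}^2\to0.$$

The proof occupies the rest of the SM. We start with two Gaussian tools.

For independent standard Gaussian vectors $h,h'$, put $h_\theta=h\cos\theta+h'\sin\theta$ and $T_\theta f(h)=\mathbb E[f(h_\theta)\mid h]$. This operator multiplies Hermite terms of degree $m$ by $\cos^m\theta$. Since $m\cos^{2(m-1)}\theta\le\sin^{-2}\theta$,

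$$\mathbb E|\nabla T_\theta f|^2\le\frac{\mathbb Ef^2}{\sin^2\theta},\qquad \mathbb E|T_\theta\nabla f|^2\le\frac{\mathbb Ef^2}{\sin^2\theta}. \tag{S1}$$

The first bound holds for $f\in L^2$ and the second for Lipschitz $f$. The next lemma uses the Maurey–Pisier rotation argument [15].

**Lemma 1.** *If $f$ is convex and Lipschitz, then $\mathbb E|\nabla f(h)-\nabla f(h_\theta)|\le\theta\,\mathbb E[h\cdot\nabla f(h)]$.*

*Proof.* By mollification we may assume that $f$ is smooth. The vector $dh_\theta/d\theta$ is standard Gaussian and independent of $h_\theta$. Hence $\mathbb E|\frac d{d\theta}\nabla f(h_\theta)|\le\mathbb E\|\nabla^2f\|_F$. By convexity this is at most $\mathbb E\operatorname{tr}\nabla^2f=\mathbb E[h\cdot\nabla f]$. Integrate over the angle. ∎

Define the cavity function $\Phi(h)=G|_{g_1=h}-\mathbb E_1G$, which is determined by the entries outside row 1. Its gradient at $g_1$ is

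$$p:=\nabla\Phi(g_1)=(M-I)e_1/\sqrt n,\qquad |p|\le1.$$

Thus $\Phi$ is convex, even, centered, and 1-Lipschitz. By permutation symmetry,

$$\mathbb E|p|^2=(1-\tfrac1n)u,\qquad \mathbb E[g_1\cdot p]=\tfrac1n\mathbb E\operatorname{tr}(AM)\le\mathbb E\|A\|\le C. \tag{S2}$$

With $T_\theta$ acting on row 1, Lemma 1 and $|p|\le1$ give

$$\mathbb E|p-T_\theta p|^2\le C\theta. \tag{S3}$$

The following deficit measures how far the response $p$ is from being linear in $g_1$.

**Lemma 2.** *Let $D=\frac12\mathbb E|p|^2-\mathbb E\Phi(g_1)^2$. Then $D\ge0$, and $D\to0$ implies $u\to0$.*

*Proof.* Only Hermite components $\Phi_m$ of even degree $m\ge2$ occur. We have $\nabla\Phi_2(h)=Bh$, where $B=\mathbb E_1[p\,g_1^{\mathsf T}]$ is the averaged Hessian. Hence $B\succeq0$ and $\|B\|_F\le1$, and Eq. (S2) gives $\mathbb E\operatorname{tr}B\le C$. Moreover,

$$D=\sum_{m\ge4}\left(\tfrac m2-1\right)\mathbb E\Phi_m^2\ge\tfrac14\sum_{m\ge4}m\,\mathbb E\Phi_m^2=\tfrac14\mathbb E|p-Bg_1|^2.$$

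Project on the top eigenvector of $B$ and use $|p|\le1$. This gives $4D\ge\mathbb E(\|B\|\,|Z|-1)_+^2$, with $Z$ an independent standard Gaussian.

If $D\to0$, then $\|B\|\to0$ in probability. Therefore $\|B\|_F^2\le\min(1,\|B\|\operatorname{tr}B)$ tends to zero in mean. So does $\mathbb E|p|^2=\mathbb E\|B\|_F^2+\mathbb E|p-Bg_1|^2$. ∎

From now on we assume $\eta\to0$. It suffices to prove that every subsequence has a further subsequence on which $D\to0$.

## S2. The macroscopic modes

Put $\Lambda=M/n$ and $\Lambda'=\mathbb E_1\Lambda$. Both are positive semidefinite with trace one, and

$$\mathbb E\|\Lambda-\Lambda'\|_F^2\le\eta+2/n\to0.$$

Let $\lambda_a$ be the eigenvalues of $\Lambda$. Pass to a subsequence on which the probability measures $\mathbb E\sum_a\lambda_a\delta_{\lambda_a}$ converge weakly to a measure $\nu$ on $[0,1]$.

Fix $\epsilon\in(0,1)$ such that neither $\epsilon$ nor $\epsilon^{1/6}$ is an atom of $\nu$. Until the last step, limits are taken as $n\to\infty$ at fixed $\epsilon$. Write $X\simeq Y$ when $X-Y\to0$ in mean square, in the Euclidean or Frobenius norm.

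Let $f$ be constant on $[0,\epsilon]$ and Lipschitz on each of $(\epsilon,\epsilon^{1/6}]$ and $(\epsilon^{1/6},1]$. We claim that

$$f(\Lambda)\simeq f(\Lambda'). \tag{S4}$$

For globally Lipschitz $f$, this follows from the standard inequality $\|f(\Lambda)-f(\Lambda')\|_F\le\operatorname{Lip}(f)\|\Lambda-\Lambda'\|_F$.

In general, choose Lipschitz functions $f_0$ and $\chi$ with $|f-f_0|\le C_f\chi$ and $0\le\chi\le1$. We may take $\chi$ supported in an arbitrarily small closed neighborhood $\mathcal N\subset[\epsilon/2,1]$ of the two jump points. Then

$$\limsup\mathbb E\|\chi(\Lambda')\|_F^2=\limsup\mathbb E\|\chi(\Lambda)\|_F^2\le2\nu(\mathcal N)/\epsilon.$$

Shrinking $\mathcal N$ proves Eq. (S4).

Since $|p-\sqrt n\Lambda e_1|=n^{-1/2}$, Eq. (S4) and permutation symmetry also give

$$\mathbb E|f(\Lambda')p|^2=\mathbb E\operatorname{tr}\left[\Lambda^2f(\Lambda)^2\right]+o(1). \tag{S5}$$

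Now define

$$P=\mathbf 1\{\Lambda>\epsilon\},\qquad S=\Lambda^{1/2}P,\qquad W=\Lambda^{-1/2}P,\qquad x_i=\sqrt n\,Se_i.$$

Define $P',S',W'$ in the same way from $\Lambda'$. The primed matrices do not depend on row 1.

The vectors $x_i$ lie in the range of $P$, whose dimension is at most $1/\epsilon$. They satisfy $|x_i|^2\le M_{ii}=1$ and $\frac1n\sum_ix_ix_i^{\mathsf T}=S^2$. Because $0\preceq S\preceq\epsilon^{-1/2}\Lambda$, every coordinate of every $x_i$ has modulus at most $(\epsilon n)^{-1/2}$. Finally,

$$x_1\simeq W'p,\qquad x_j\simeq\sqrt n\,S'e_j\simeq\mathbb E_1x_j\quad(j\ne1). \tag{S6}$$

The first relation follows from $W\simeq W'$. The others follow from symmetry and the identity $\frac1n\sum_j|x_j-\sqrt nS'e_j|^2=\|S-S'\|_F^2$.

## S3. The cavity equation

Let $\Pi$ average over the component $(I-P')g_1$ of row 1, and put $\bar\Phi=\Pi\Phi$. This function is again convex, even, centered, and 1-Lipschitz. Its gradient is $\nabla\bar\Phi(g_1)=P'\Pi p$. We show that this gradient nearly determines $x_1$.

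**Lemma 3.** *Let $\bar x=W'\nabla\bar\Phi(g_1)$. Then*

$$\limsup\mathbb E|x_1-\bar x|^2\le\rho(\epsilon):=C\epsilon^{1/6}+\nu\big((0,\epsilon^{1/6}]\big),$$

*and $\rho(\epsilon)\to0$ as $\epsilon\to0$.*

*Proof.* The Gaussian Poincaré inequality and Eq. (S5) give

$$\mathbb E(\Phi-\bar\Phi)^2\le\mathbb E|(I-P')p|^2\le\epsilon+o(1).$$

Put $q=\nabla(\Phi-\bar\Phi)(g_1)=(1-P'\Pi)p$. The operator $1-P'\Pi$ is an orthogonal projection that commutes with $T_\theta$. Thus Eq. (S3) gives $\mathbb E|q-T_\theta q|^2\le C\theta$. Equation (S1) gives $\mathbb E|T_\theta q|^2\le(\epsilon+o(1))/\sin^2\theta$. Taking $\theta=\epsilon^{1/3}$ yields $\mathbb E|q|^2\le C\epsilon^{1/3}+o(1)$.

By Eq. (S6), $x_1-\bar x\simeq W'q=(1-\Pi)W'p$. Split this vector along the eigenspaces of $\Lambda'$. Eigenvalues above $\epsilon^{1/6}$ contribute at most $\epsilon^{-1/6}\mathbb E|q|^2$ to its mean square. For eigenvalues in $(\epsilon,\epsilon^{1/6}]$, drop the projection $1-\Pi$ and use Eq. (S5). They contribute at most $\nu((\epsilon,\epsilon^{1/6}])+o(1)$. ∎

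Next, the law of $x_1$ under resampling of row 1 reproduces the empirical law of all the $x_i$.

**Lemma 4.** *Let $V$ be a function on the unit ball of $\mathbb R^n$, determined by the entries outside row 1. Suppose that $V(x)=V(P'x)$ and that $V$ is $L_0$-Lipschitz, with $L_0$ fixed. Then*

$$\mathbb E\Big|\frac1n\sum_iV(x_i)-\mathbb E_1V(x_1)\Big|\to0.$$

*Proof.* Fix $m\ge1$ and put $t_i=x_i^{\otimes m}$. The map $x\mapsto x^{\otimes m}$ is $m$-Lipschitz on the unit ball. So Eq. (S6) and symmetry give $t_i\simeq\mathbb E_jt_i$ for $j\ne i$. It follows that

$$|\mathbb E\langle t_1-\mathbb E_1t_1,\ t_2-\mathbb E_2t_2\rangle|\le\left(\mathbb E|t_2-\mathbb E_1t_2|^2\right)^{1/2}\to0,$$

and hence $\frac1n\sum_it_i\simeq\frac1n\sum_i\mathbb E_it_i$.

Exchanging spins $1$ and $i$ permutes only entries in those two rows. Therefore $\mathbb E_1\mathbb E_it_i$ and $\mathbb E_1\mathbb E_it_1$ differ only by a swap of coordinates $1$ and $i$ in each tensor factor. This swap moves each $x_j$ by at most $4(\epsilon n)^{-1/2}$. Thus, uniformly in $i\ne1$,

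$$\mathbb E_it_i\simeq\mathbb E_1\mathbb E_it_i\simeq\mathbb E_1\mathbb E_it_1\simeq\mathbb E_1t_1.$$

We conclude that $\frac1n\sum_ix_i^{\otimes m}\simeq\mathbb E_1x_1^{\otimes m}$ for every $m$.

In each dimension up to $1/\epsilon$, the $L_0$-Lipschitz functions on the unit ball that vanish at $0$ form a compact set. Finitely many polynomials therefore approximate them all to any given accuracy. So $V-V(0)$ is uniformly close to a polynomial whose degree and coefficient-tensor norms are bounded independently of $n$ and $g$. The convergence of moments now gives the claim. ∎

## S4. Energy of the macroscopic modes

For vectors $v_1,\dots,v_n$ in a Euclidean unit ball, put

$$K(v)=\frac1n\sum_{i<j}A_{ij}\,v_i\cdot v_j.$$

By Cauchy–Schwarz,

$$|K(v)-K(\tilde v)|\le\|A\|\Big(\frac1n\sum_i|v_i-\tilde v_i|^2\Big)^{1/2}. \tag{S7}$$

**Lemma 5.** $\mathbb EK(x)=\mathbb E[g_1\cdot\nabla\bar\Phi(g_1)]+o(1)$.

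*Proof.* Fix $0<\theta<\epsilon$, and obtain $\hat x_i$ from $x_i$ by applying $T_\theta$ to row $i$. Then $\hat x_i$ is smooth in that row, with bounded derivatives. Equations (S3) and (S6) and symmetry give

$$\mathbb E|x_i-\hat x_i|^2\le C\theta/\epsilon+o(1). \tag{S8}$$

Smoothing row $j$ commutes with $\mathbb E_1$, so $\hat x_j\simeq\mathbb E_1\hat x_j$ for $j\ne1$. By Eq. (S1), $\sum_j\mathbb E|\partial_{1j}\hat x_1|^2\le\sin^{-2}\theta$, where $\partial_{ij}=\partial/\partial g_{ij}$.

The entry $g_{ij}$ belongs to both rows $i$ and $j$, so we may integrate by parts in it. By symmetry,

$$\mathbb EK(\hat x)=n^{-1/2}\sum_{j\ne1}\mathbb E[\partial_{1j}\hat x_1\cdot\hat x_j].$$

By Cauchy–Schwarz, replacing $\hat x_j$ with $\mathbb E_1\hat x_j$ costs $o(1)$. Integrating by parts in reverse then gives

$$\mathbb EK(\hat x)=\mathbb E[\hat x_1\cdot\hat z]+o(1),\qquad \hat z=n^{-1/2}\sum_{j\ne1}g_{1j}\,\mathbb E_1\hat x_j.$$

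Both $\hat z$ and $S'g_1$ are linear in $g_1$, with coefficients independent of $g_1$. Using Eqs. (S6) and (S8) and $|S'e_1|^2\le1/n$, we obtain

$$\mathbb E|\hat z-S'g_1|^2\le\frac1n+\frac1n\sum_{j\ne1}\mathbb E|\mathbb E_1\hat x_j-\sqrt nS'e_j|^2\le C\theta/\epsilon+o(1).$$

Together with Eqs. (S6)–(S8), this shows that

$$\limsup\big|\mathbb EK(x)-\mathbb E[W'p\cdot S'g_1]\big|\le C\sqrt{\theta/\epsilon}.$$

Let $\theta\to0$. Finally, $\mathbb E[W'p\cdot S'g_1]=\mathbb E[p\cdot P'g_1]=\mathbb E[g_1\cdot P'\Pi p]$. ∎

## S5. A uniform upper bound on the energy

We use Slepian's inequality [16]: if two centered Gaussian vectors have equal variances, the one with larger covariances has the stochastically smaller maximum. Its exponential form below is a one-step case of Guerra's bound [17], and was used for GS energies by Stojnic [18]. Refuting a replica-symmetric value by such a bound goes back to Toninelli [19]. We need a version that holds for all configurations and potentials at once.

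**Lemma 6.** *Fix $y>0$, $L_0<\infty$, and the unit ball $\mathbb B$ of $\mathbb R^s$. There are random variables $\zeta_n\ge0$ with $\mathbb E\zeta_n\to0$ such that, for all $v\in\mathbb B^n$ and all $L_0$-Lipschitz $V:\mathbb B\to\mathbb R$,*

$$K(v)\le\frac1n\sum_iV(v_i)+\frac1y\ln\mathbb E_h\,e^{yV^*(Q^{1/2}h)}-\frac y4\|Q\|_F^2+\zeta_n. \tag{S9}$$

*Here $Q=\frac1n\sum_iv_iv_i^{\mathsf T}$, $V^*(z)=\sup_{a\in\mathbb B}[a\cdot z-V(a)]$, and $\mathbb E_h$ averages over a fresh standard Gaussian vector $h$.*

*Proof.* Let $\mathcal B(v)$ be the infimum over $V$ of the first three terms on the right. Fix a deterministic $v$, and let $\mathcal O$ be its orbit under permutations of the $n$ vectors. Both $Q$ and $\mathcal B$ are constant on $\mathcal O$. With fresh standard Gaussian scalars $Z_i$ and vectors $h_i$, define on $\mathcal O$

$$X(v)=nK(v)+\frac1{\sqrt{2n}}\sum_{i=1}^nZ_i|v_i|^2+\sqrt{\frac n2}\,\|Q\|_FZ_0,\qquad Y(v)=\sum_{i=1}^nv_i\cdot Q^{1/2}h_i.$$

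For $v,\tilde v\in\mathcal O$, put $R=\frac1n\sum_iv_i\tilde v_i^{\mathsf T}$. The covariance of $X$ is $\frac n2(\|R\|_F^2+\|Q\|_F^2)$, and that of $Y$ is $n\operatorname{tr}(QR)$. Their difference is $\frac n2\|R-Q\|_F^2$, which is nonnegative and vanishes when $v=\tilde v$. Slepian's inequality gives $\mathbb Ee^{y\max X}\le\mathbb Ee^{y\max Y}$.

On the left, integrate out $Z_0$ and remove the other $Z_i$ by Jensen's inequality. On the right, use $Y(v)\le\sum_i[V(v_i)+V^*(Q^{1/2}h_i)]$ and optimize over $V$. The result is

$$\mathbb E\exp\Big(yn\max_{\mathcal O}(K-\mathcal B)\Big)\le1.$$

Let $\Sigma$ be a finite $\delta$-net of $\mathbb B$. The set $\Sigma^n$ has at most $(n+1)^{|\Sigma|}$ orbits, so

$$\mathbb E\max_{\Sigma^n}(K-\mathcal B)_+\le\frac{\ln\left(1+(n+1)^{|\Sigma|}\right)}{yn}\to0.$$

Rounding each $v_i$ to $\Sigma$ changes $K$ by at most $\delta\|A\|$. It changes $\mathcal B$ by an amount that vanishes with $\delta$, uniformly in $n$ and $v$. Indeed, $V$ is $L_0$-Lipschitz, $V^*$ is 1-Lipschitz, and $Q\mapsto Q^{1/2}$ is uniformly continuous on bounded sets in fixed dimension. Thus $\zeta_n=\sup_{\mathbb B^n}(K-\mathcal B)_+$ has mean tending to zero. ∎

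## S6. Proof of the Proposition

Fix $0<y\le1$ and $0<\delta\le1/16$. On the unit ball of $\mathbb R^n$, define

$$V(a)=\sup_{h\in\mathbb R^n}\left[a\cdot S'h-\bar\Phi(h)-\tfrac\delta2|S'h|^2\right].$$

The even convex function $\bar\Phi$ is smallest at $0$, so the supremum may be restricted to $|S'h|\le2/\delta$. Hence $V$ is $(2/\delta)$-Lipschitz, and it meets the hypotheses of Lemma 4.

Apply Lemma 6 to $x$, with $V$ restricted to the range of $P$ and written in orthonormal coordinates there. This is allowed although $x$, $V$, and $P$ depend on $g$, because Eq. (S9) is uniform and only finitely many dimensions $s\le1/\epsilon$ occur. Here $Q^{1/2}=S$. We estimate the three terms of Eq. (S9) in turn.

*First term.* Convexity gives

$$\bar\Phi(h)\ge\bar\Phi(g_1)+\bar x\cdot S'h-g_1\cdot\nabla\bar\Phi(g_1).$$

Therefore

$$V(x_1)\le g_1\cdot\nabla\bar\Phi(g_1)-\bar\Phi(g_1)+\frac{|x_1-\bar x|^2}{2\delta}.$$

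Since $\bar\Phi$ is centered, Lemmas 3–5 yield

$$\mathbb E\,\frac1n\sum_iV(x_i)\le\mathbb EK(x)+\frac{\rho(\epsilon)}{2\delta}+o(1). \tag{S10}$$

*Second term.* By the definition of $V$,

$$V^*(Sh)\le\bar\Phi(h)+U(h),\qquad U(h)=\tfrac\delta2|S'h|^2+|(S-S')h|.$$

The function $\bar\Phi$ is centered and 1-Lipschitz, and $\|S\|_F,\|S'\|_F\le1$. Gaussian concentration therefore bounds $\mathbb E_he^{4|\bar\Phi|}$ and $\mathbb E_he^{4U}$ by absolute constants. Also $(\mathbb E_hU^2)^{1/2}\le C(\delta+\|S-S'\|_F)$. Taylor's formula, the bound $e^{yU}\le1+yUe^U$, and Hölder's inequality give

$$\mathbb E_he^{y(\bar\Phi+U)}\le1+\tfrac{y^2}2\mathbb E_h\bar\Phi^2+Cy^3+Cy\left(\delta+\|S-S'\|_F\right).$$

Using $\mathbb E\bar\Phi^2\le\mathbb E\Phi^2$ and $S\simeq S'$, we obtain

$$\mathbb E\,\frac1y\ln\mathbb E_he^{yV^*(Sh)}\le\frac y2\,\mathbb E\Phi(g_1)^2+C(y^2+\delta)+o(1). \tag{S11}$$

*Third term.* Since $\operatorname{tr}\Lambda=1$,

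$$\mathbb E\|Q\|_F^2=\mathbb E\operatorname{tr}(\Lambda^2P)\ge\mathbb E\operatorname{tr}\Lambda^2-\epsilon\ge\mathbb E|p|^2-\epsilon. \tag{S12}$$

Insert Eqs. (S10)–(S12) into the expectation of Eq. (S9). The energy $\mathbb EK(x)$ cancels, leaving

$$\frac y2\limsup D\le\frac{\rho(\epsilon)}{2\delta}+\frac\epsilon4+C(y^2+\delta).$$

The deficit $D$ does not depend on $\epsilon$, $\delta$, or $y$. Let $\epsilon\to0$ through allowed values, and then let $\delta\to0$. This gives $\limsup D\le Cy$ for every $y\in(0,1]$, so $D\to0$. Lemma 2 now gives $u\to0$. ∎
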